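\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\def\ep{\epsilon}
\def\la{\lambda}
\def\pa{\partial}
\def\les{\lesssim}
\def\Lb{\underline{L}}
\def\ab{\underline{\alpha}}
\def\R{\mathbb{R}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\E{\mathrm{E}}
\def\p{\mathsf{p}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\D}{\mbox{$D \mkern-13mu /$\,}}
\newcommand{\nabb}{\mbox{$\nabla \mkern-13mu /$\,}}
\newcommand{\lap}{\mbox{$\Delta \mkern-13mu /$\,}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
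\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{On the final state of large Yang-Mills fields outside de Sitter black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Yang-Mills equations with a compact gauge group outside a subextremal Schwarzschild-de Sitter or Reissner-Nordstr\"om-de Sitter black hole. The data are smooth and otherwise arbitrary: they need not be small, symmetric or free of charge. We prove that the curvature and all its covariant derivatives are bounded uniformly in time, up to the horizons. Moreover, modulo gauge, the solution converges in $C^\infty$ to a compact connected set of stationary solutions, each of which is the sum of a static magnetic solution and a Coulomb field commuting with it. The proof uses no Morawetz estimate for the full field. It combines a trilinear estimate at the level of the energy, a smoothing argument which goes through the photon sphere, and unique continuation from the two horizons.
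\end{abstract}

\section{Introduction}

\subsection{Yang-Mills equations outside a black hole}
Let $\mathbf G$ be a compact Lie group, with an invariant inner product on its Lie algebra $\mathfrak g$. Let $A$ be a connection on a principal $\mathbf G$-bundle over a four dimensional spacetime, with covariant derivative $D=\nabla+[A,\cdot\,]$ and curvature $F$. The Yang-Mills equations are
\begin{equation}\label{YM}\tag{YM}
D^\mu F_{\mu\nu}=0.
\end{equation}
They are gauge invariant and conformally invariant.

Smooth data give global smooth solutions. This is due to Eardley-Moncrief \cite{EM} in Minkowski space, where Klainerman-Machedon \cite{KM} later treated data of finite energy, and to Chru\'sciel-Shatah \cite{CS} on every globally hyperbolic spacetime (see also \cite{Gh}). What remains is to describe large solutions for large time. In Minkowski space the expected answer is decay. Glassey-Strauss \cite{GS} proved decay of the local energy. Wei-Yang-Yu \cite{WYY}, the starting point of this paper, proved pointwise decay for large data without charge under almost critical weighted assumptions. They map the future of a hyperboloid conformally to a bounded cone, on which a Gronwall argument with energy fluxes can be closed.

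Outside a black hole decay is false. Apart from Coulomb fields and monopoles, the Schwarzschild exterior carries infinitely many static non-abelian solutions, which H\"afner-Huneau \cite{HH} proved to be unstable. Bizo\'n-Rostworowski-Zengino\u{g}lu \cite{BRZ} studied large spherically symmetric magnetic solutions numerically and found that they settle down to static ones; see also \cite{BK}. Within the same ansatz Ghanem-H\"afner \cite{GH} proved decay for small energy. Convergence of all large solutions to stationary states has been proved for related models which reduce to one space dimension, such as equivariant wave maps on a wormhole \cite{Ro}. For the linear Maxwell equations on the backgrounds of this paper we refer to Keller \cite{Ke} and Mokdad \cite{Mo}. We know of no earlier description of the long time behavior of large non-abelian fields without symmetry on a black hole background.

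There are two obstacles. First, the stationary solutions rule out a coercive Morawetz estimate for $F$, and a large solution is not close to any known one that could be subtracted. Second, the Gronwall argument now runs over an infinite time interval and gives only bounds which grow with time. Such bounds do not prevent the energy from moving to ever higher frequencies while it stays trapped at the photon sphere. We overcome both obstacles when the cosmological constant is positive.

\subsection{Main results}
Consider the metric
\[
-f\,d\bar t^{\,2}+f^{-1}dr^2+r^2g_{S^2},\qquad f=1-\frac{2M}{r}+\frac{e^2}{r^2}-\frac{\Lambda r^2}{3},\qquad M,\Lambda>0,
\]
in the subextremal range. The exterior is the interval between the event horizon $r_-$ and the cosmological horizon $r_+$, which are simple zeros of $f$. On it $f/r^2$ has a single critical point, the photon sphere $r_0$. This is a nondegenerate maximum, with value $V_0$, say. Put
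\[
y=\frac{1}{\sqrt{V_0}}\Big(\frac1{r_0}-\frac1r\Big),\qquad b(y)=\operatorname{sgn}(y)\sqrt{1-\frac{f}{r^2V_0}},\qquad t=\sqrt{V_0}\,\bar t-\int_0^y\frac{b}{1-b^2}.
\]
After division by $r^2$ the metric becomes
\begin{equation}\label{metric}
g=-dt^2+(dy-b(y)dt)^2+g_{S^2}.
\end{equation}
It extends smoothly across the future horizons $\cH_\pm=\{y=y_\pm\}$. All that we use about $b$ is that it is smooth on a compact interval $I$ containing $[y_-,y_+]$ in its interior, and that
\begin{equation}\label{bprop}
b'>0\ \text{ on } I,\qquad b(0)=0,\qquad b(y_\pm)=\pm1.
\end{equation}

By a \emph{solution} we mean a smooth solution of \eqref{YM} on $\cM=[0,\infty)\times I\times S^2$, on any principal $\mathbf G$-bundle. Since $|b|>1$ on $\pa I$, the region $\cM$ lies in the domain of dependence of any neighborhood of $\{0\}\times I\times S^2$ in $\{t=0\}$. By \cite{CS}, all smooth data on such a neighborhood which satisfy the Gauss constraint give a solution. We write $\Sigma=[y_-,y_+]\times S^2$, $\Sigma_t=\{t\}\times\Sigma$, $T=\pa_t$ and $\rho=F(\pa_t,\pa_y)$. Tensors are measured in the orthonormal frame of Section \ref{sec:prelim}, which is regular at the horizons.

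The first theorem excludes a transfer of energy to high frequencies.

\begin{Thm}\label{thm:bound}
For every solution and every $k\ge0$,
\[
\sup_{t\ge0}\ \sup_{\Sigma_t}|D^kF|<\infty.
\]
\end{Thm}

We call a solution on $\R\times\Sigma$ \emph{Coulomb-static} if
\begin{equation}\label{CS}
i_TF=\rho\,dy,\qquad D\rho=0.
\end{equation}
In this case the curvature of $B=A+y\rho\,dt$ is annihilated by $i_T$. Hence, in a suitable gauge,
\[
A=B-y\rho\,dt,
\]
where $B$ is a time independent connection on $\Sigma$ which itself solves \eqref{YM}, and $\rho$ is parallel for $B$. The last term is, up to gauge, the Coulomb potential $\rho\,d\bar t/r$. It vanishes if $B$ has no nonzero parallel adjoint section.

The second theorem is our main result. It identifies the final state.

\begin{Thm}\label{thm:final}
Let $A$ be any solution.
\begin{enumerate}
\item Every sequence $t_n\to\infty$ has a subsequence along which the translates $A(t_n+\cdot\,)$ converge, after gauge transformations, in $C^\infty_{\rm loc}(\R\times\Sigma)$ to a Coulomb-static solution.
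\item For every $k\ge0$,
\[
\lim_{t\to\infty}\ \sup_{\Sigma_t}\big(|D^k(i_TF-\rho\,dy)|+|D^{k+1}\rho|\big)=0.
\]
\item The gauge classes of the limits in (1) form a compact connected set in the $C^\infty$ topology. Each limit has the initial energy of $A$ on $\Sigma_0$, minus the total flux through the two horizons.
\end{enumerate}
\end{Thm}

The energy here is the one associated with the Killing field $T$; see \eqref{defE}.

\begin{cor}\label{cor}
If one of the limits in Theorem \ref{thm:final} is isolated among the gauge classes of Coulomb-static solutions of the same energy, then $A$ converges to it as $t\to\infty$. A solution which is periodic in time up to gauge is Coulomb-static between the horizons.
\end{cor}

The third theorem classifies the solutions that do not radiate.

\begin{Thm}\label{thm:rigid}
Let $A$ be a smooth solution of \eqref{YM} on $\R\times\Sigma$ such that $D^kF$ is bounded for every $k$. If $F(T,X)=0$ for all vectors $X$ tangent to $\cH_+$ or $\cH_-$, then $A$ is Coulomb-static.
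\end{Thm}

\begin{Remark}
Charges are allowed throughout. By (2), the radial electric field becomes covariantly constant. Thus whatever non-abelian charge distribution is present initially, only a charge which commutes with the limiting holonomy survives.
\end{Remark}

\begin{Remark}
Three things are not proved. We obtain no rate of convergence. We do not exclude a drift along a continuum of Coulomb-static solutions of equal energy. Finally, the case $\Lambda=0$ is not covered: null infinity is then a point where $b'=0$, and both the smoothing and the unique continuation argument need $b'>0$.
\end{Remark}

\subsection{Strategy of the proof}
The energy decreases only through its flux across the horizons. Hence any limit of time translates has zero flux, and Theorem \ref{thm:final} follows from compactness (Theorem \ref{thm:bound}) and rigidity (Theorem \ref{thm:rigid}). This scheme is familiar from the stabilization of damped semilinear waves \cite{DLZ}. The main difficulty is compactness. The nonlinearity contains a derivative, only the energy is known to be bounded, and there are trapped null geodesics.

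We prove that a uniform local $H^s$ bound for $F$ implies a uniform local $H^{s+\delta}$ bound, with $\delta>0$ independent of $s$. We start from $s=0$. In local gauges, Strichartz estimates bound the interaction of $A$ and $F$ with an arbitrarily small loss of derivatives. This just fails to suffice. Using the null structure, which goes back to \cite{KM} and which we use in the spinor form of \cite{DFS}, we turn the loss into a gain of a power of the frequency of $A$. As a result the energy at frequency $\la$ is transported along null geodesics up to an error $\la^{-\delta}$ per unit time, however large the solution is.

Let $\eta$ be the frequency dual to $y$. Along null geodesics of \eqref{metric} it obeys $\dot\eta=-b'\eta$. This contraction lies behind the commutation vector field of Holzegel-Kauffman \cite{HK}, which Mavrogiannis \cite{Ma} used on Schwarzschild-de Sitter. It also contains the red-shift at the horizons \cite{DR,Va}. It yields one escape function, which shows that in time average the high frequency energy lies near the photon sphere. A second, logarithmic one, in the spirit of \cite{WZ}, shows that this energy has $|\eta|\les\la^{\delta/4}$. The uncertainty principle then forces it to be small.

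For rigidity, zero flux implies that in a radial gauge $\pa_tA$ vanishes to infinite order on the horizon. A Carleman estimate for a wave equation coupled to a transport equation, as in \cite{IK}, propagates this up to the photon sphere, but not beyond. Since there are two horizons, we reach the photon sphere from both sides. An elliptic argument joins the two halves.

\subsection{Outline of the paper}
Section \ref{sec:prelim} contains the null decomposition and two linear lemmas. In Section \ref{sec:energy} we bound the energy and study the solution in local gauges. Section \ref{sec:tri} gives the trilinear estimate. Theorems \ref{thm:bound}, \ref{thm:rigid} and \ref{thm:final} are proved in Sections \ref{sec:point}, \ref{sec:rigid} and \ref{sec:final}.

\section{Preliminaries and notations}\label{sec:prelim}

Let $e_0=\pa_t+b\pa_y$, $e_3=\pa_y$, and let $e_1,e_2$ be an oriented orthonormal frame of $S^2$. Set $L=e_0+e_3$, $\Lb=e_0-e_3$ and
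\[
\alpha_i=F(L,e_i),\quad \ab_i=F(\Lb,e_i),\quad \rho=F(e_0,e_3),\quad \sigma=F(e_1,e_2).
\]
We have $[L,\Lb]=b'(L-\Lb)$, and both $L$ and $\Lb$ have divergence $b'$. Let $\D$, $\dv$, $\curl$ be the gauge covariant operators on the spheres and let $({*}\xi)_i=\varepsilon_{ij}\xi_j$. Then \eqref{YM} and the Bianchi identity read
\begin{equation}\label{null}
\begin{aligned}
&D_L\rho=-\dv\alpha,&& D_L\sigma=\curl\alpha,&& (D_{\Lb}+b')\alpha=-\D\rho-{*}\D\sigma,\\
&D_{\Lb}\rho=\dv\ab,&& D_{\Lb}\sigma=\curl\ab,&& (D_L+b')\ab=\D\rho-{*}\D\sigma.
\end{aligned}
\end{equation}
Define $\Psi=(\Psi_+,\Psi_0,\Psi_-)$ by $\Psi_+=\ab_1+i\ab_2$, $\Psi_0=\rho+i\sigma$, $\Psi_-=-\alpha_1+i\alpha_2$. Let $\eth_A$ and $\bar\eth_A=-\eth_A^*$ be the covariant derivatives on $S^2$ in the directions $e_1\pm ie_2$. Then \eqref{null} becomes
\begin{equation}\label{weyl}
\begin{aligned}
(D_L+b')\Psi_+&=\eth_A\Psi_0,&\qquad D_L\Psi_0&=\eth_A\Psi_-,\\
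D_{\Lb}\Psi_0&=\bar\eth_A\Psi_+,& (D_{\Lb}+b')\Psi_-&=\bar\eth_A\Psi_0.
\end{aligned}
\end{equation}
Each column is a Weyl equation, for $\psi^+=(\Psi_+,\Psi_0)$ and $\psi^-=(\Psi_0,\Psi_-)$ respectively. Their common principal part is
\[
\cD=\begin{pmatrix}L&-(e_1+ie_2)\\-(e_1-ie_2)&\Lb\end{pmatrix}=\Gamma^me_m.
\]
Here $\Gamma^0=\mathrm{Id}$, and $\Gamma^1,\Gamma^2,\Gamma^3$ are constant anticommuting Hermitian matrices with square $\mathrm{Id}$. For a $1$-form $\xi$ put $\xi_m=\xi(e_m)$ and $\Gamma(\xi)=\Gamma^m\xi_m$, so that $\det\Gamma(\xi)=-g(\xi,\xi)$. In a local trivialization, with $A$ acting by the bracket and $\eth$ the operator for $A=0$,
\begin{equation}\label{weyl2}
\cD_0\psi^\pm\pm\tfrac12b'\Gamma^3\psi^\pm+\Gamma(A)\psi^\pm=0,\qquad
\cD_0=\begin{pmatrix}L+\frac12b'&-\eth\\-\bar\eth&\Lb+\frac12b'\end{pmatrix}.
\end{equation}
Both $\cD_0$ and $\Gamma(A)$ are formally skew-adjoint, and $\cD_0-\cD$ has order zero.

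For local estimates we use coordinates $z=(t,y,x)\in\R^4$, where $x$ is one of finitely many small area preserving charts of $S^2$. We extend $b$ to $\R$ and the frame $e_1,e_2$ to $\R^2$, with constant coefficients outside compact sets. Put $\Box=g^{\alpha\beta}\pa_\alpha\pa_\beta$ and, for a $1$-form $a$ on $\R^4$, $\dv_ga=-e_0a_0+\sum_{m=1}^3e_ma_m$. We write $\|\cdot\|$ for the $L^2$ norm in spacetime and $L^qL^r$ for $L^q_tL^r_{y,x}$.

The letters $\la,\mu$ denote dyadic numbers $\ge1$, and $P_\la$ is the Littlewood-Paley projection in all four variables. A function has \emph{frequency} $\la$ if its Fourier transform is supported in $\la/2\le|\xi|\le2\la$ (in $|\xi|\le2$ if $\la=1$). For $1$-forms this refers to the components $a_m$. For a spinor $u$, a function $f$ and a $1$-form $a$ of frequency $\la$ we define
\[
\|u\|_X=\|u\|+\|\cD u\|,\qquad \|f\|_Y=\|f\|+\la^{-1}\|\Box f\|,\qquad \|a\|_Z=\|a\|_Y+\|\dv_ga\|.
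\]
The letter $\ep$ stands for an arbitrarily small positive number, which may change from line to line. Implicit constants may depend on $\ep$, on fixed cutoffs and on the solution, but never on frequencies or on the time.

\begin{Lem}\label{lem:mult}
On functions of frequency $\la$, a Fourier multiplier with values in $\mathbb C$ or in $\ell^2$ and symbol $m$ is bounded in $X$, $Y$ and $Z$ by $C(\|m\|_{L^\infty}+\la\|\nabla m\|_{L^\infty})$. Moreover
\begin{equation}\label{bern}
\|u\|_Y\les\|u\|_X,\qquad \|\Box f\|_{L^2L^\infty}\les\la^{5/2}\|f\|_Y,\qquad \|\dv_ga\|_{L^2L^\infty}\les\la^{3/2}\|a\|_Z.
\end{equation}
\end{Lem}
\begin{proof}
Each coefficient of $\cD$, $\Box$ and $\dv_g$ is a superposition of exponentials $e^{ik\cdot z}$ against a measure with finite moments. The commutator of $e^{ik\cdot z}$ with the multiplier has norm at most $|k|\|\nabla m\|_{L^\infty}$ on $L^2$. This gives the first claim. In particular each further derivative of $\cD u$, $\Box f$ or $\dv_ga$ costs a factor $\la$. Now \eqref{bern} follows from $-\Box=(2e_0-\cD)\cD+O(\pa)$ and from $\|h\|_{L^\infty(\R^3)}\les\|h\|_{L^2}^{1/4}\|\pa^2h\|_{L^2}^{3/4}$.
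\end{proof}

We use the Strichartz estimates for smooth metrics \cite{MSS,Ta}: if $2<q\le\infty$, $\frac1q+\frac1r=\frac12$ and $I'$ is a time interval of length at most $1$, then
\begin{equation}\label{str0}
\|(1-\Delta_{y,x})^{-1/q}\pa f\|_{L^q(I';L^r)}\les\inf_{t\in I'}\|\pa f(t)\|_{L^2}+\|\Box f\|_{L^1(I';L^2)}.
\end{equation}

\begin{Lem}\label{lem:str}
If $f$ has frequency $\la$, then
\[
\|f\|_{L^\infty L^2}+\la^{-1-\ep}\|f\|_{L^2L^\infty}\les\|f\|^{1/2}\|f\|_Y^{1/2}.
\]
\end{Lem}
\begin{proof}
For $\la=1$ this is Bernstein's inequality. Otherwise let $d=\|f\|_Y/\|f\|\ge1$ and cut the time axis into intervals of length $1/d$, as in \cite{BGT}. On each of them the right side of \eqref{str0} is at most $d^{1/2}\|\pa f\|_{L^2(I';L^2)}+d^{-1/2}\|\Box f\|_{L^2(I';L^2)}$. Take $q=\infty$, or $q$ close to $2$ followed by Bernstein's inequality, and sum the squares. Finally $\|f\|_{L^qL^r}\les\la^{-1}\|\pa f\|_{L^qL^r}$ for all $q,r$.
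\end{proof}

\section{A uniform energy estimate and local gauges}\label{sec:energy}

Let $\E_a(t,y)=\int_{S^2}|\Psi_a|^2$ for $a\in\{+,0,-\}$, and $\E=\E_++2\E_0+\E_-$. Up to a constant factor, the energy of $T$ is
\begin{equation}\label{defE}
\cE(t)=\int_{y_-}^{y_+}\big((1+b)\E_++2\E_0+(1-b)\E_-\big)\,dy.
\end{equation}

\begin{Prop}\label{prop:energy}
Every solution satisfies
\begin{equation}\label{flux}
\cE'(t)=-4\E_+(t,y_+)-4\E_-(t,y_-),\qquad \sup_{t\ge0}\int_I\E(t,y)\,dy<\infty.
\end{equation}
\end{Prop}
\begin{proof}
The two columns of \eqref{weyl} give $(L+2b')\E_++\Lb\E_0=0$ and $L\E_0+(\Lb+2b')\E_-=0$. Adding them with weights $1+b$ and $1-b$, we get
\[
\pa_t\big((1+b)\E_++2\E_0+(1-b)\E_-\big)+\pa_y\big((1+b)^2\E_+-(1-b)^2\E_-\big)=0.
\]
This proves the first claim. Adding them without weights, we get
\[
\pa_t\E+\pa_y\big((b+1)\E_++2b\E_0+(b-1)\E_-\big)+b'(\E_++\E_-)=2b'\E_0.
\]
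Integrate this over $I$ against $\varpi=\exp(-K\operatorname{dist}(y,[y_-,y_+]))$ with $K=2\max b'$. Outside $[y_-,y_+]$ we have $|b|>1$. So the boundary terms have a good sign, and $\varpi'$ contributes at most $-2K\varpi\E_0$ there. Inside, $\int2b'\E_0\les\cE(t)\le\cE(0)$. Hence $\frac d{dt}\int\varpi\E\le-c\int\varpi\E+C\cE(0)$ with $c>0$.
\end{proof}

Fix an open interval $J\supset[y_-,y_+]$ whose closure lies in the interior of $I$. Cover $[1,\infty)\times\bar J\times S^2$ by coordinate balls $U_j\subset\cM$ of a common small radius. We take them to be the translates of finitely many balls by multiples of a fixed time. By \eqref{flux}, $\|F\|_{L^2(U_j)}$ is as small as we wish, uniformly in $j$, if the radius is small.

Uhlenbeck's theorem \cite{Uh} states that a smooth connection on a ball in $\R^4$ with $\|F\|_{L^2}$ below an absolute constant has a gauge, smooth in the interior, in which
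\begin{equation}\label{coul}
\sum_\alpha\pa_\alpha A_\alpha=0,\qquad \|A\|_{L^4}+\|\pa A\|_{L^2}\le C\|F\|_{L^2}.
\end{equation}
We fix such a gauge on each $U_j$. Let $\Delta$ be the Euclidean Laplacian of $\R^4$ and let $*$ denote any bilinear expression with smooth coefficients. Then
\begin{equation}\label{ell}
\Delta A_\beta=\sum_\alpha\pa_\alpha\big(F_{\alpha\beta}-[A_\alpha,A_\beta]\big).
\end{equation}
The transition functions $h$ between two of these gauges, in any representation, are unitary and satisfy $dh=A*h+A'*h$, where $A,A'$ are the two connection forms.

We say that a field defined in each gauge belongs to $\cB^s(L^qL^r)$ if
\[
\|P_\la(\chi f)\|_{L^qL^r}\les\la^{-s+\ep}
\]
for every $\ep>0$ and every $\chi\in C_c^\infty(U_j\cap\{y\in J\})$, uniformly under time translation of $U_j$ and $\chi$. For transition functions the cutoff is supported in both balls. We abbreviate $\cB^s(L^2L^2)=H^{s-}$. Our induction hypothesis is
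\begin{equation}\label{Hs}\tag{$H_s$}
\Psi\in\cB^s(L^\infty L^2).
\end{equation}
It holds for $s=0$ by Proposition \ref{prop:energy}.

\begin{Prop}\label{prop:local}
Assume \eqref{Hs} for some $s\ge0$. Then
\[
A\in\cB^{s+1}(L^\infty L^2)\cap\cB^0(L^2L^\infty),\qquad h\in\cB^{s+1/2}(L^\infty L^\infty),\qquad A*\Psi\in H^{s-},
\]
and for every cutoff $\chi$ as above
\begin{equation}\label{XZ}
\|P_\la(\chi\psi^\pm)\|_X+\la\|P_\la(\chi A)\|_Z\les\la^{-s+\ep}.
\end{equation}
\end{Prop}
\begin{proof}
All estimates are local, and we shrink the cutoffs without comment.

\emph{Step 1: elliptic bounds.} By \eqref{ell}, $\chi A=\Delta^{-1}\pa(A*\chi A)+R$. The term $R$ collects the contributions of $F$ and of the derivatives of $\chi$. It is bounded in $L^5(\R^4)$ and locally in $L^\infty L^5$, because $F\in L^\infty L^2$ and $A\in L^4$. The Hardy-Littlewood-Sobolev inequality gives $\|\Delta^{-1}\pa(A*\chi A)\|_{L^5}\le C\|A\|_{L^4(U_j)}\|\chi A\|_{L^5}$ with $C$ absolute. This can be absorbed by \eqref{coul}, so $A$ is locally bounded in $L^5$. Next, $\Delta^{-1}\pa(A*\chi A)$ is locally bounded in $W^{1,5/2}(\R^4)\subset L^\infty L^5$. Thus $A*A\in L^\infty L^2$, and \eqref{ell} gives $A\in\cB^1(L^\infty L^2)$.

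By Bernstein's inequality, if $k,k'\ge1$, the product of elements of $\cB^k(L^\infty L^2)$ and $\cB^{k'}(L^\infty L^2)$ lies in $\cB^{\min(k,k')-1/2}(L^\infty L^2)$, and in fact in $\cB^{\min(k,k',k+k'-3/2)}(L^\infty L^2)$. Each use of \eqref{ell} therefore gains half a derivative, until $A\in\cB^{s+1}(L^\infty L^2)$. In the same way the equation for $h$, starting from $dh\in L^\infty L^2$, gives $h\in\cB^{s+2}(L^\infty L^2)\subset\cB^{s+1/2}(L^\infty L^\infty)$.

\emph{Step 2: dispersive bounds.} Suppose that $A\in\cB^{-\kappa}(L^2L^\infty)$ with $0<\kappa\le\frac12$. By Step 1 this is true for $\kappa=\frac12$. In $P_\la(A*\Psi)$ the frequencies $\les\la$ of $A$ contribute $O(\la^{\kappa+\ep})$ in $L^2$. For $\mu\gg\la$ and $r=2/\kappa$, interpolation gives $\|P_\mu A\|_{L^2L^r}\les\mu^{-\kappa^2+\ep}$. Hence, by Bernstein's inequality, these frequencies contribute $O(\la^{3/r})$. Equation \eqref{weyl2} now gives $\|P_\la(\chi\psi^\pm)\|_X\les\la^{3\kappa/2+\ep}$, and Lemma \ref{lem:str} gives $F\in\cB^{-1-3\kappa/4}(L^2L^\infty)$. Also $A*A\in\cB^{1/2}(L^\infty L^2)\subset\cB^{-1}(L^2L^\infty)$. By \eqref{ell} we obtain $A\in\cB^{-3\kappa/4}(L^2L^\infty)$. Iterating, we find
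\[
A\in\cB^0(L^2L^\infty),\qquad \Psi\in\cB^{-1}(L^2L^\infty),\qquad A*\Psi\in H^{0-}.
\]

\emph{Step 3: proof of \eqref{XZ}.} In a product of two dyadic pieces, estimate the one of lower frequency in $L^2L^\infty$ and the other in $L^\infty L^2$. When the frequencies are comparable, put $A$ in $L^2L^\infty$. This gives $A*\Psi\in H^{s-}$ for $s>0$, and $A*A\in H^{(s+1)-}$ for $s\ge0$. The bound for $\psi^\pm$ follows from \eqref{weyl2}. It implies $\Box F\in H^{(s-1)-}$, while \eqref{YM} gives $g^{\beta\gamma}\pa_\gamma F_{\alpha\beta}\in H^{s-}$. Apply $\Box$ and $g^{\beta\gamma}\pa_\gamma$ to \eqref{ell} and use $A\in H^{(s+1)-}$ for the commutators. We get $\Delta\Box A\in H^{(s-2)-}$ and $\Delta\dv_gA\in H^{(s-1)-}$. Hence $\Box A\in H^{s-}$ and $\dv_gA\in H^{(s+1)-}$, which is the bound for $A$.
\end{proof}

\section{A trilinear estimate}\label{sec:tri}

Lemma \ref{lem:str} proves the next estimate with $\mu^{1+\ep}$ in place of $\mu^{1-\delta_0}$. The point is the gain, and the fact that it is uniform in $\la_1$ and $\la_2$.

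\begin{Prop}\label{prop:tri}
There is an absolute constant $\delta_0>0$ with the following property. If the complex $1$-form $a$ has frequency $\mu$ and the $\mathbb C^2$-valued functions $u,u'$ have frequencies $\la_1,\la_2$, then
\[
\Big|\int_{\R^4}\langle\Gamma(a)u,u'\rangle\,dz\Big|\les\mu^{1-\delta_0}\|a\|_Z\|u\|_X\|u'\|_X.
\]
\end{Prop}
\begin{proof}
Normalize $\mu\|a\|_Z=\|u\|_X=\|u'\|_X=1$. By symmetry assume $\la_2\le\la_1$. The integral then vanishes unless $\mu\les\la_1$. Lemma \ref{lem:str} gives
\begin{equation}\label{triv}
\|a\|_{L^2L^\infty}\les\mu^\ep,\qquad \|u\|_{L^\infty L^2}+\|u'\|_{L^\infty L^2}\les1,
\end{equation}
so we may assume that $\mu$ is large. Put $\vartheta=\mu^{-\kappa}$ with a small $\kappa>0$. We show that the integral is
\begin{equation}\label{goal}
O\big(\mu^\ep\vartheta^{1/20}+\vartheta^{-C}\mu^{-1/2}\big)
\end{equation}
with $C$ absolute. The proposition follows on taking $\kappa=1/(4C)$.

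If $\la_2\le\vartheta^{1/20}\la_1$, then $\mu\sim\la_1$, and the integral is at most $\|a\|\|u\|_{L^\infty L^2}\|u'\|_{L^2L^\infty}\les\mu^{-1}\la_2^{1+\ep}$. This is acceptable. So assume $\la_2\ge\vartheta^{1/20}\la_1$.

Decompose $u=\sum u_\iota$ smoothly into $O(\vartheta^{-3})$ pieces, with Fourier supports in double cones of aperture $\vartheta$ about Euclidean unit covectors $\pm\zeta_\iota\in\R^4$. For each $\iota$ write $a=a_\iota+a_\iota^\perp$. Here $a_\iota$ is localized within angle $4\vartheta$ of $\pm\zeta_\iota$, and $a_\iota^\perp$ at angle at least $3\vartheta$.

We will use the following fact. Smooth cutoffs to a cone within a dyadic annulus have kernels bounded in $L^1$, uniformly in the aperture. If $f$ has its Fourier support in such a region, of aperture $\theta$ about $\zeta$, then
\begin{equation}\label{cone}
\zeta_\alpha f=\pa_\alpha(\zeta\cdot\pa)^{-1}f+\theta Rf,\qquad \zeta_\alpha\zeta_\beta f=\pa_\alpha\pa_\beta(\zeta\cdot\pa)^{-2}f+\theta Rf.
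\end{equation}
The letter $R$ denotes various multipliers whose kernels are $O(1)$ in $L^1$. By Lemma \ref{lem:mult} all these multipliers are $O(\theta^{-1})$ on $X$, $Y$ and $Z$.

\emph{Step 1: the transversal part.} Decompose $u_\iota$ and $a_\iota^\perp$ further into cones of aperture $\theta=\vartheta^4$. In total there are $O(\vartheta^{-24})$ pairs of pieces. Fix one pair, with axes $\zeta$ and $\zeta'$, and let $u,a,u'$ now denote scalar components of these pieces and of $u'$. Set
\[
q_1=g(\zeta,\zeta),\qquad q_2=g(\zeta',\zeta'),\qquad q_3=g(\zeta,\zeta').
\]
These are functions of $z$. A Lorentzian metric does not vanish on any $2$-plane, and the lines through $\zeta$ and $\zeta'$ make an angle $\ge\vartheta$. Hence $|q_1|+|q_2|+|q_3|\gtrsim\vartheta^2$ everywhere. So $1=\sum f_iq_i$, where $f_i=q_i/\sum q_k^2$ is $O(\vartheta^{-2})$ and its derivatives are bounded by powers of $\vartheta^{-1}$.

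Let $U=(\zeta\cdot\pa)^{-1}u$ and $B=(\zeta'\cdot\pa)^{-1}a$. By \eqref{cone},
\begin{align*}
q_1au&=a\,\Box(\zeta\cdot\pa)^{-2}u+\cdots,\qquad q_2au=u\,\Box(\zeta'\cdot\pa)^{-2}a+\cdots,\\
q_3au&=\tfrac12\big(\Box(BU)-B\Box U-U\Box B\big)+\cdots.
\end{align*}
The dots stand for sums of terms $\theta c(z)(Ra)(Ru)$, with $c$ smooth and bounded with its derivatives. Insert these identities in $\int f\,au\,\overline{u'}$, where $f$ and its first two derivatives are $O(\vartheta^{-C})$. The displayed terms contribute $O(\vartheta^{-C}\mu^{-1/2})$. Indeed, up to factors $\vartheta^{-C}$, Lemmas \ref{lem:mult} and \ref{lem:str} give
\begin{gather*}
\|\Box(\zeta\cdot\pa)^{-2}u\|+\|U\|_{L^\infty L^2}\les\la_1^{-1},\qquad \|\Box U\|\les1,\qquad \|B\|_{L^2L^\infty}\les\mu^{\ep-1},\\
\|\Box(\zeta'\cdot\pa)^{-2}a\|_{L^2L^\infty}+\mu^{-1}\|\Box B\|_{L^2L^\infty}\les\mu^{-1/2}.
\end{gather*}
In the term $\Box(BU)$ we integrate by parts, and the transpose of $\Box$ applied to $f\overline{u'}$ has $L^2$ norm $O(\vartheta^{-C}\la_2)$, with $\la_2\le\la_1$.

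The dotted terms give integrals of the original form, with the same Fourier supports, in which $\sup|f|$ has been multiplied by $O(\theta\vartheta^{-2})=O(\vartheta^2)$. We start with $f=1$, repeat the argument $13$ times, and bound what remains by \eqref{triv}. Summing over all pairs, the transversal part is $O(\vartheta^2\mu^\ep+\vartheta^{-C}\mu^{-1/2})$.

\emph{Step 2: the parallel part.} The frequencies of $a_\iota u_\iota$ lie within $O(\vartheta\la_1)$ of the line through $\zeta_\iota$. So in $\int\langle\Gamma(a_\iota)u_\iota,u'\rangle$ we may replace $u'$ by its localization $u'_\iota$ to a double cone of aperture $C\vartheta^{19/20}$ about that line. These cones have overlap $O(\vartheta^{-3/20})$. Lemmas \ref{lem:mult} and \ref{lem:str} give
\begin{equation}\label{square}
\sum_\iota\big(\|u_\iota\|^2+\vartheta\|u_\iota\|_{L^\infty L^2}^2\big)\les1,\qquad
\sum_\iota\big(\|u'_\iota\|^2+\vartheta\|u'_\iota\|_{L^\infty L^2}^2\big)\les\vartheta^{-3/20}.
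\end{equation}
For a unit covector $\zeta$ we have the pointwise bound
\begin{equation}\label{nullform}
|\langle\Gamma(a)u,u'\rangle|\les|g(\zeta,a)||u||u'|+|a||\Gamma(\zeta)u||u'|+|a||u||\Gamma(\zeta)u'|.
\end{equation}
If $|\zeta(e_0)|$ is small, this holds because $\Gamma(\zeta)$ is invertible. Otherwise it follows from the identity
\[
2\zeta(e_0)\Gamma(a)=\Gamma(\zeta)\Gamma(a)+\Gamma(a)\Gamma(\zeta)-2a(e_0)\Gamma(\zeta)-2g(\zeta,a).
\]
By \eqref{cone} and \eqref{bern},
\begin{gather*}
\|g(\zeta_\iota,a_\iota)\|_{L^2L^\infty}\les\vartheta\mu^\ep+\vartheta^{-C}\mu^{-1/2},\\
\|\Gamma(\zeta_\iota)u_\iota\|\les\vartheta\|u_\iota\|+\vartheta^{-C}\mu^{-1},\qquad
\|\Gamma(\zeta_\iota)u'_\iota\|\les\vartheta^{19/20}\|u'_\iota\|+\vartheta^{-C}\mu^{-1}.
\end{gather*}
Integrate \eqref{nullform} with H\"older's inequality in $L^2L^\infty\times L^2L^2\times L^\infty L^2$ and sum in $\iota$ using \eqref{square}. Since $\frac{19}{20}-\frac12-\frac3{40}=\frac38$, the parallel part is $O(\mu^\ep\vartheta^{3/8}+\vartheta^{-C}\mu^{-1/2})$. This proves \eqref{goal}.
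\end{proof}

\section{The pointwise estimates for the solutions}\label{sec:point}

In this section we assume \eqref{Hs} for some $s\ge0$ and improve it.

Fix $\chi\in C_c^\infty(J)$ with $0\le\chi\le1$ and $y\chi'\le0$, equal to $1$ near $[y_-,y_+]$. Choose $0<\ep_0<\frac14$ so that $|b|\ge1+2\ep_0$ on $\supp\chi'$. Take cutoffs $\chi_j\in C_c^\infty(U_j\cap\{y\in J\})$, compatible with the time translations, such that $\sum\chi_j^2=1$ near $[2,\infty)\times\supp\chi\times S^2$. We write $\Psi_{a,j}$ and $\psi_j^\pm$ for $\chi_j\Psi_a$ and $\chi_j\psi^\pm$, expressed in the gauge of $U_j$.

Let $(\tau,\eta)$ be dual to $(t,y)$, and put
\[
\omega=\tau+b\eta,\qquad v=-\eta/\omega.
\]
On a null geodesic, $\omega$ is the frequency and $v\in[-1,1]$ is the radial velocity, both relative to $e_0$.

For $2\le\nu\le\la$, let $S(\la,\nu)$ be the class of real symbols $p(t,y,\tau,\eta)$ supported in $t\ge2$, $y\in\supp\chi$, $|\tau|+|\eta|\sim\la$, and satisfying
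\[
|\pa_{t,y}^k\pa_\tau^l\pa_\eta^mp|\les\la^{-l}(\nu+|\eta|)^{-m}\quad\text{for all }k,l,m.
\]
Let $\Op(p)$ be the left quantization in $(t,y)$, with $x$ as a parameter, and let $\p=\frac12(\Op(p)+\Op(p)^*)$. We use the standard calculus \cite[Chapter 18]{Ho}, whose small parameter here is $\nu^{-1}$. The operators are bounded on $L^2$. Products and adjoints are given by their principal symbols up to $O(\nu^{-1})$. If $p\ge0$, then $\p\ge-C\nu^{-1}$ (the sharp G\aa rding inequality). The operators and all remainders are $O(\la^{-\infty})$ away from $|\tau|+|\eta|\sim\la$. So a remainder of size $\nu^{-1}$, evaluated on two of our fields in one ball, costs $O(\nu^{-1}\la^{-2s+\ep})$.

We also record a consequence of \eqref{XZ} and of $\det\Gamma(\xi)=\omega^2-\eta^2-\xi_1^2-\xi_2^2$:
\begin{equation}\label{elliptic}
\begin{minipage}{0.85\textwidth}
$\cD$ is elliptic where $|v|\ge1+\ep_0$ and where $|\tau|+|\eta|\ll|\xi|$. The part of $P_\mu\psi_j^\pm$ microlocalized in these regions has norm $O(\mu^{-1-s+\ep})$.
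\end{minipage}
\end{equation}
In particular $\|\p P_\mu\psi_j^\pm\|\les\mu^{-1-s+\ep}$ for $\mu\gg\la$.

Fix a cutoff $\varphi(v)$ which equals $1$ for $|v|\le1+\ep_0$ and vanishes for $|v|\ge1+2\ep_0$. Define
\[
Q_a(p)=\sum_j\langle\p\Psi_{a,j},\Psi_{a,j}\rangle,\qquad Q(p)=(Q_++2Q_0+Q_-)(\varphi^2p).
\]
Only the balls meeting the support of $p$ contribute. For $Q$ it suffices that $p$ be defined, and lie in the symbol class, on $|v|\le2$. There $|\tau|+|\eta|\sim|\omega|$. Finally put
\[
\cL p=\pa_tp+(b+v)\pa_yp-b'\eta\,\pa_\eta p-b'v^2p.
\]

\begin{Prop}\label{prop:transport}
There is an absolute constant $0<\delta<\frac1{20}$ with the following property. Let $p\in S(\la,\nu)$ be supported in a time interval of length $O(\ell)$, where $\ell\ge1$. Then $|Q(p)|\les\ell\la^{-2s+\ep}$, and
\begin{align}
Q(p)&\ge-C\ell\,\nu^{-1}\la^{-2s+\ep}\qquad\text{if $p\ge0$ on $|v|\le1+2\ep_0$},\label{garding}\\
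|Q(\cL p)|&\les\ell\,\nu^{-\delta}\la^{-2s+\ep}.\label{transport}
\end{align}
\end{Prop}
\begin{proof}
There are $O(\ell)$ relevant balls, so the first two claims follow from the calculus. For \eqref{transport} we first consider $p$ supported in $|v|\le2$. We write $\approx$ for equality up to $O(\nu^{-\delta}\la^{-2s+\ep})$ per ball. Put
\[
H_\pm=\pa_t+(b\pm1)\pa_y-b'\eta\,\pa_\eta.
\]
The operator $\p$ commutes with $\eth$ and $\bar\eth$. Hence $[\cD_0,\p]$ is the quantization of $\diag(H_+p,H_-p)$, up to $O(\nu^{-1})$. The remainder has this size because $|\eta\,\pa_\eta^2p|\les\nu^{-1}$. Multiply \eqref{weyl2} by $\chi_j$, pair it with $\p\psi_j^\pm$ and take the real part. This gives
\begin{equation}\label{comm}
\big\langle\Op\diag(H_+p\mp b'p,\,H_-p\pm b'p)\psi_j^\pm,\psi_j^\pm\big\rangle
\approx2\re\langle\Gamma(A)\psi_j^\pm,\p\psi_j^\pm\rangle-2\re\langle\Gamma(d\chi_j)\psi^\pm,\p\psi_j^\pm\rangle.
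\end{equation}
In Steps 1 and 2 we drop the index $\pm$ and put $\mu_0=\nu^{1/4}$. Decomposing $p$ dyadically in $\eta$, we see that the kernel of $\p$ is bounded by a convolution kernel with first moment $O(\nu^{-1})$. Thus
\begin{equation}\label{lip}
\|[\p,f]\|_{L^2\to L^2}\les\nu^{-1}\|\pa f\|_{L^\infty}.
\end{equation}

\emph{Step 1: the nonlinear term.} Multiply $A$ by a cutoff equal to $1$ on $\supp\chi_j$, and split the result as $a_<+a_>$ at frequency $\mu_0$. Since $\Gamma(a_<)$ is skew-adjoint, its contribution is $\langle[\p,\Gamma(a_<)]\psi_j,\psi_j\rangle$. We have $\|\pa a_<\|_{L^\infty}\les\mu_0^2$ by Proposition \ref{prop:local}. So by \eqref{lip} this contribution is $O(\nu^{-1/2}\la^{-2s+\ep})$.

For $a_>$, decompose $\p\psi_j=\sum_\mu\p P_\mu\psi_j$. Up to rapidly decreasing errors, $\p P_\mu\psi_j$ has frequency comparable to $\mu$, and vanishes if $\mu\ll\la$. As in Proposition \ref{prop:local}, $\Gamma(a_>)\psi_j\in H^{s-}$. By \eqref{elliptic}, the terms with $\mu\gg\la$ therefore contribute $O(\la^{-1-2s+\ep})$. The remaining terms have frequency $\sim\la$. Their $X$ norm is $O(\la^{-s+\ep})$, by \eqref{XZ} and because $[\cD,\p]$ is bounded. We now decompose $a_>$ and the first factor $\psi_j$ dyadically. Proposition \ref{prop:tri} and \eqref{XZ} bound the result by
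\[
\sum_{\mu>\mu_0,\ \la_1}\mu^{-\delta_0-s+\ep}\la_1^{-s+\ep}\la^{-s+\ep}\les\mu_0^{-\delta_0}\la^{-2s+\ep}.
\]
The sum is restricted to those $\mu,\la_1$ for which the two largest of $\mu,\la_1,\la$ are comparable.

\emph{Step 2: the cutoff term.} We first check that the gauge does not matter. Let $u,u'\in H^{s-}\cap L^2$ be compactly supported in $U_j\cap U_k\cap\{y\in J\}$. Let $h$ be the transition function, including the rotation of the frame, multiplied by a cutoff equal to $1$ on their supports. Then
\[
\langle hu,\p hu'\rangle-\langle u,\p u'\rangle=\langle hu,[\p,h]u'\rangle.
\]
Split $h=h_<+h_>$ at frequency $\mu_0$. The commutator with $h_<$ is handled by \eqref{lip}. Since $h\in\cB^{s+1/2}(L^\infty L^\infty)$, the parts of $h_>u'$ and $h_>^*hu$ at frequencies $\gtrsim\la$ have norm $O(\mu_0^{-1/3}\la^{-s+\ep})$. Hence $\langle hu,\p hu'\rangle\approx\langle u,\p u'\rangle$.

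Now insert $\sum_k\chi_k^2=1$ into the last term of \eqref{comm}, commute the smooth cutoffs with $\p$, and pass from the gauge of $U_j$ to that of $U_k$. We get
\[
\sum_j\langle\Gamma(d\chi_j)\psi,\p\psi_j\rangle\approx\sum_k\Big\langle\Gamma\Big(\sum_j\chi_jd\chi_j\Big)\psi_k,\p\psi_k\Big\rangle\approx0,
\]
because $\sum_j\chi_jd\chi_j=0$ near the support of $p$.

Adding \eqref{comm} for both signs and all $j$, and writing $H_0=\frac12(H_++H_-)$, we have shown
\begin{equation}\label{T0}
(Q_++2Q_0+Q_-)(H_0p)+(Q_+-Q_-)(\pa_yp)-(Q_+-2Q_0+Q_-)(b'p)\approx0.
\end{equation}

\emph{Step 3: polarization.} Since $\bar\eth=-\eth^*$ and $\p$ is self-adjoint,
\[
\im\langle\eth\Psi_{0,j},\p\Psi_{+,j}\rangle=\im\langle\bar\eth\Psi_{+,j},\p\Psi_{0,j}\rangle.
\]
By \eqref{XZ} and \eqref{elliptic}, we may replace $\eth\Psi_{0,j}$ by $L\Psi_{+,j}$ and $\bar\eth\Psi_{+,j}$ by $\Lb\Psi_{0,j}$, with an error $O(\la^{-2s+\ep})$. The symbols of $L$ and $\Lb$ are $i\omega(1-v)$ and $i\omega(1+v)$. Replace $p$ by $p/\omega$, which gains a factor $\la^{-1}$ in all errors. Arguing in the same way for $\psi^-$, we obtain
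\begin{align*}
R_1(p)&:=Q_+((1-v)p)-Q_0((1+v)p)\approx0,\\
R_2(p)&:=Q_0((1-v)p)-Q_-((1+v)p)\approx0.
\end{align*}
The combinations $R_1(p)+R_2(p)$ and $R_1((1+v)p)-R_2((1-v)p)$ give
\[
(Q_+-Q_-)(p)\approx(Q_++2Q_0+Q_-)(vp),\qquad (Q_+-2Q_0+Q_-)(p)\approx(Q_++2Q_0+Q_-)(v^2p).
\]
Thus \eqref{T0} says that $(Q_++2Q_0+Q_-)(\cL p)\approx0$. Apply this to $\varphi^2p$. The terms in which $\varphi$ is differentiated are supported in $|v|\ge1+\ep_0$, and they are negligible by \eqref{elliptic}. This proves \eqref{transport}.
\end{proof}

\begin{Prop}\label{prop:gain}
If \eqref{Hs} holds, then so does $(H_{s+\delta^2/16})$.
\end{Prop}
\begin{proof}
Let $\la$ be large. Inequalities between symbols are understood on $|v|\le1+2\ep_0$.

\emph{Step 1: the first escape function.} Let $m(r)$ be $r^{-1/2}$ times a smooth nondecreasing function which is $0$ for $r\le\frac14$ and $1$ for $r\ge\frac12$. Then $rm'+m\ge m/2$. With $c_0=\frac12\min b'$ put
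\[
p_\la=f(y)\,m(|\omega|/\la),\qquad f=\chi\exp\Big(-c_0\int_0^yb\Big).
\]
The vector field in $\cL$ sends $\omega$ to $-b'v^2\omega$. Also $(b+v)\chi'\le0$ by the choice of $\ep_0$. Therefore
\[
\cL p_\la=(b+v)f'm-b'v^2f\,(rm'+m)\le-c_0(b^2+bv+v^2)p_\la\le-\tfrac12c_0(b^2+v^2)p_\la.
\]
The symbol $p_\la$ is a sum over dyadic $\la'\gtrsim\la$ of $(\la/\la')^{1/2}$ times symbols in $S(\la',\la')$. Apply Proposition \ref{prop:transport} to each piece and sum. Let $w(t)\ge0$ be bounded with all its derivatives and supported in an interval of length $O(\ell)$ in $[2,\infty)$. We obtain
\begin{equation}\label{mor}
\tfrac12c_0\,Q\big(w(b^2+v^2)p_\la\big)\le Q(w'p_\la)+O(\ell\la^{-2s-\delta+\ep}).
\end{equation}
Fix a nonzero real $W\in C_c^\infty((0,1))$ and put $w_\ell(t)=W((t-t_1)/\ell)^2$, with any $t_1\ge2$. Since $w_\ell'=O(\ell^{-1})$, it follows that
\begin{equation}\label{mor2}
Q\big(w_\ell(b^2+v^2)p_\la\big)\les\la^{-2s+\ep}\qquad\text{for }1\le\ell\les\la^\delta.
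\end{equation}

\emph{Step 2: the photon sphere.} Let $\nu=\la^{\delta/4}$ and $1\le\ell\les\la^\delta$. Take $\beta\in C_c^\infty((\frac12,4))$ equal to $1$ on $[1,2]$, and $\chi_0\in C_c^\infty((y_-,y_+))$ equal to $1$ near $0$. Put
\[
q=\chi_0(y)\beta(|\omega|/\la),\qquad \Xi=\log(1+\eta^2/\nu^2).
\]
The symbol $w_\ell q^2\Xi/\log\la$ lies in $S(\la,\nu)$, and
\[
\cL(w_\ell q^2\Xi)=-2b'w_\ell q^2\frac{\eta^2}{\nu^2+\eta^2}+w_\ell'q^2\Xi+w_\ell\,\Xi\,\cL(q^2).
\]
Since $\chi_0'$ vanishes near $y=0$, we have $|\cL(q^2)|\les(b^2+v^2)p_\la$. Proposition \ref{prop:transport} and \eqref{mor2} therefore give
\begin{equation}\label{eta}
Q\Big(w_\ell q^2\frac{\eta^2}{\nu^2+\eta^2}\Big)\les\la^{-2s+\ep}(1+\ell\nu^{-\delta}).
\end{equation}
We now use the uncertainty principle in the variable $y$:
\[
\|u\|^2\les\nu^2\|yu\|^2+\Big\langle\frac{-\pa_y^2}{\nu^2-\pa_y^2}u,u\Big\rangle.
\]
To prove it, note that by Bernstein's inequality the frequencies $|\eta|\le\nu$ of $u$ have norm at most $\frac12\|u\|$ on $|y|\le c/\nu$, if $c$ is small. Apply it to $u=\Op(W((t-t_1)/\ell)\varphi q)\Psi_{a,j}$ and sum over $a$ and the relevant $j$.

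The sum of the terms $\|yu\|^2$ involves only symbols in $S(\la,\la)$. As $y^2q^2\les b^2p_\la$, it is $O(\la^{-2s+\ep})$ by \eqref{mor2}. The sum of the last terms is the left side of \eqref{eta}, up to $O(\ell\nu^{-1}\la^{-2s+\ep})$. This bounds $Q(w_\ell q^2)$. Since $f\beta^2\les q^2+b^2p_\la$, we conclude that
\begin{equation}\label{avg}
Q\big(w_\ell f\beta(|\omega|/\la)^2\big)\les\la^{-2s+\ep}\big(\la^{\delta/2}+\ell\la^{-\delta^2/4}\big).
\end{equation}

Now fix $\ell=\la^{3\delta/4}$. We have $p_\la\les\sum_{\la'\ge\la/4}(\la/\la')^{1/2}f\beta(|\omega|/\la')^2$. Summing \eqref{avg} over $\la'$ gives
\begin{equation}\label{avg2}
\ell^{-1}Q(w_\ell p_\la)\les\la^{-2s-\delta^2/4+\ep}.
\end{equation}

\emph{Step 3: from time averages to unit intervals.} Let $t_0\ge5$. Let $w_*\ge0$ be a translate of a fixed bump function, supported in $[t_0-2,t_0+2]$ and equal to $1$ on $[t_0-1,t_0+1]$. If $t_0\ge\ell+4$, take $t_1=t_0-2-\ell$, and define a compactly supported $w\ge0$ by
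\[
w'=c\,\ell^{-1}w_\ell-w_*,
\]
where $c$ makes the integral of the right side vanish. By \eqref{mor}, \eqref{garding} and \eqref{avg2},
\begin{equation}\label{unit}
Q(w_*p_\la)\le c\,\ell^{-1}Q(w_\ell p_\la)+O(\ell\la^{-2s-\delta+\ep})\les\la^{-2s-\delta^2/4+\ep}.
\end{equation}
If $t_0<\ell+4$, replace $\ell^{-1}w_\ell$ by a fixed bump supported in $[2,3]$. Its contribution is $O(\la^{-\infty})$, because it involves finitely many smooth functions $\psi_j^\pm$. So \eqref{unit} holds for all $t_0\ge5$.

Let $\chi_1(y)$ be a cutoff supported where $\chi=1$. By \eqref{unit} and \eqref{garding} we control the part of $\chi_1\psi_j^\pm$ with $|v|\le1+\ep_0$ and $|\omega|\sim\la$. The rest of $P_\la(\chi_1\psi_j^\pm)$ is controlled by \eqref{elliptic}. Hence
\[
\|P_\la(\chi_1\psi_j^\pm)\|\les\la^{-s-\delta^2/8+\ep}
\]
uniformly in $j$. The finitely many balls meeting $t\le6$ need no argument, since the solution is smooth there. Multiplication by $h\in\cB^{s+1/2}(L^\infty L^\infty)$ preserves $H^{(s+\delta^2/8)-}$. So we can use $\sum\chi_j^2=1$ to recover $\Psi$ in every gauge. As $\chi$ may be taken equal to $1$ on any compact subset of $J$, we get $\Psi\in H^{(s+\delta^2/8)-}$. Lemma \ref{lem:str} and \eqref{XZ} now give $(H_{s+\delta^2/16})$.
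\end{proof}

\subsection{The proof of Theorem \ref{thm:bound}}
By Propositions \ref{prop:energy} and \ref{prop:gain}, \eqref{Hs} holds for every $s$. By Proposition \ref{prop:local}, the connection forms and the transition functions are then bounded in every $C^k$ on compact subsets of the sets $U_j\cap\{y\in J\}$, uniformly under time translation. Finitely many such compact subsets and their translates cover $[1,\infty)\times\Sigma$. The theorem follows. \qed

\section{Solutions without flux through the horizons}\label{sec:rigid}

Let $A$ be as in Theorem \ref{thm:rigid}, and put $V=1-b^2$. We have $T=L$ on $\cH_-$ and $T=\Lb$ on $\cH_+$. So the hypothesis says that $\Psi_\pm=0$ on $\cH_\pm$.

Define adjoint sections $\Phi_\pm$ on $\R\times\Sigma$ by $D_y\Phi_\pm=\rho$ and $\Phi_\pm|_{\cH_\pm}=0$. Parallel transport along $\cH_-$, and then in the direction $\pa_y$, defines the \emph{left gauge}. In it $A_y=0$ everywhere and $A_t=0$ on $\cH_-$. Thus $\Phi_-=-A_t$ and
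\begin{equation}\label{dtA}
\pa_tA=i_TF-D\Phi_-.
\end{equation}
On $\cH_-$ the connection is a time independent connection $A^0$ on $S^2$. We write $\nabb$ and $\lap$ for its covariant derivative and Laplacian. Since $\pa_yA_\mu=F_{y\mu}$, induction on the number of derivatives shows that $A-A^0$ and $\Psi$ are bounded with all their derivatives in $\pa_t,\pa_y,\nabb$. The \emph{right gauge} is defined in the same way from $\cH_+$.

Differentiating \eqref{weyl}, we see that $(-D_{\Lb}D_L+\D^i\D_i)\Psi$ is a sum of terms linear in $(\Psi,D\Psi)$ and terms quadratic in $\Psi$. The coefficients depend only on $y$. Let $(w,u)$ be the first variation of $(A,\Psi)$ along a family of solutions with $A_y=0$, and put $W=(w,\pa_tw,\nabb w)$. Linearizing this equation and $\pa_yA_\mu=F_{y\mu}$, we get
\begin{equation}\label{lin}
\begin{aligned}
|(-\Lb L+\lap)u|&\les|u|+|\pa_tu|+|\pa_yu|+|\nabb u|+|W|,\\
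|\pa_yW|&\les|u|+|\pa_tu|+|\nabb u|.
\end{aligned}
\end{equation}

\begin{Lem}\label{lem:taylor}
In the left gauge, $\pa_tA$ and $\pa_t\Psi$ vanish to infinite order on $\cH_-$.
\end{Lem}
\begin{proof}
Suppose that on $\cH_-$ the derivatives $\pa_y^iA$ for $i\le k$ and $\pa_y^i\Psi$ for $i<k$ are independent of $t$. This is true for $k=0$. We claim that $\pa_y^k\Psi_0$ and $\pa_y^k\Psi_-$ are independent of $t$ on $\cH_-$. For $k=0$ this holds because $\Psi_-=0$ and $\pa_t\Psi_0=\eth_A\Psi_-=0$ there. For $k\ge1$ it follows by applying $\pa_y^{k-1}$ to the second row of \eqref{weyl}, since $\Lb=\pa_t-2\pa_y$ on $\cH_-$.

Next apply $\pa_y^k$ to the equation for $\Psi_+$. On $\cH_-$ we have $b+1=0$ and $A_t=0$. Hence $(\pa_t+(k+1)b'(y_-))\pa_y^k\Psi_+$ is independent of $t$. As $b'(y_-)\ne0$ and $\pa_y^k\Psi_+$ is bounded for $t\in\R$, this function is itself independent of $t$. Finally $\pa_y^{k+1}A_\mu=\pa_y^kF_{y\mu}$ closes the induction.
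\end{proof}

\begin{Prop}\label{prop:half}
We have $i_TF=D\Phi_-$ for $y\le0$ and $i_TF=D\Phi_+$ for $y\ge0$.
\end{Prop}
\begin{proof}
The hypotheses \eqref{bprop} are symmetric under reflection of $y$, so it suffices to treat $y<0$. By \eqref{dtA} we must show that $w=\pa_tA$ vanishes there in the left gauge. The pair $(w,u)=(\pa_tA,\pa_t\Psi)$ satisfies \eqref{lin}.

Introduce the static coordinates $r_*=\int_0^yV^{-1}$ and $t_*=t+\int_0^ybV^{-1}$. In them
\[
\pa_t=\pa_{t_*},\qquad V\pa_y=\pa_{r_*}+b\pa_{t_*},\qquad (1-b)L=\pa_{t_*}+\pa_{r_*},\qquad (1+b)\Lb=\pa_{t_*}-\pa_{r_*}.
\]
Let $P=-\pa_{t_*}^2+\pa_{r_*}^2+V\lap$ and $N(u)=|u|+|\pa_{t_*}u|+|\pa_{r_*}u|+V^{1/2}|\nabb u|$. Multiplying \eqref{lin} by $V$ gives
\begin{equation}\label{lin2}
|Pu|\les N(u)+|W|,\qquad |(\pa_{r_*}+b\pa_{t_*})W|\les N(u).
\end{equation}
By Lemma \ref{lem:taylor}, the functions $u,W$ and their derivatives are $O(e^{kr_*})$ as $r_*\to-\infty$ for every $k$, uniformly in $t_*$. Multiplying $u$ and $W$ by $1/\cosh t_*$ preserves \eqref{lin2}. So we may assume that they also decay exponentially in $t_*$.

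Fix $r_1<0$. For $r_*\le r_1$ we have $\pa_{r_*}V=-2bb'V\ge cV$ with $c>0$. Let $\tilde u$ be supported in $r_*\le r_1$ and have the decay just described. Put $\phi=e^{-Kr_*}\tilde u$ with $K\ge1$. Then $e^{-Kr_*}P\tilde u=(P+K^2)\phi+2K\pa_{r_*}\phi$. Integration by parts with respect to $dt_*dr_*d\mathrm{vol}_{S^2}$ gives
\begin{align*}
\|e^{-Kr_*}P\tilde u\|^2&=\|(P+K^2)\phi\|^2+4K^2\|\pa_{r_*}\phi\|^2+2K\int(\pa_{r_*}V)|\nabb\phi|^2,\\
\|\pa_{t_*}\phi\|^2+K^2\|\phi\|^2&=\langle(P+K^2)\phi,\phi\rangle+\|\pa_{r_*}\phi\|^2+\int V|\nabb\phi|^2.
\end{align*}
Multiply the second identity by $K$ and use the first to bound its right side. This proves the first of the Carleman estimates
\[
K\|e^{-Kr_*}N(\tilde u)\|^2\les\|e^{-Kr_*}P\tilde u\|^2,\qquad
K^2\|e^{-Kr_*}\widetilde W\|^2\le\|e^{-Kr_*}(\pa_{r_*}+b\pa_{t_*})\widetilde W\|^2.
\]
The second holds because $\pa_{r_*}+b\pa_{t_*}$ is skew-adjoint.

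Apply them to $u$ and $W$ multiplied by a cutoff in $r_*$, which is supported in $r_*\le r_1$ and equals $1$ for $r_*\le r_2$, where $r_2<r_1$. For large $K$ the right sides of \eqref{lin2} are absorbed. The terms with derivatives of the cutoff are $O(e^{-2Kr_2})$. Letting $K\to\infty$, we find $u=W=0$ for $r_*<r_2$. Since $r_2<0$ is arbitrary, the proposition follows.
\end{proof}

\begin{Prop}\label{prop:glue}
The section $\xi=\Phi_--\Phi_+$ is parallel on $\R\times\Sigma$.
\end{Prop}
\begin{proof}
By definition $D_y\xi=0$. By Proposition \ref{prop:half}, both smooth $1$-forms $i_TF-D\Phi_\pm$ vanish to infinite order on $\{y=0\}$. Hence so does $D\xi$. By symmetry it suffices to show that $D\xi=0$ for $y\ge0$.

Work in the right gauge. There $\xi$ is independent of $y$, and $A$ is independent of $t$ for $y\ge0$. So every time translate $\xi'$ of $\xi$ is independent of $y$, and $D\xi'$ vanishes to infinite order as $y\downarrow0$. Such a section is parallel along $\{y=0\}$, so it is determined by its value at one point. The translates thus span a finite dimensional space, which is invariant under $\pa_t$. Let $\xi_1,\dots,\xi_d$ be a basis, and put
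\[
w=(D\xi_i)_{i\le d},\qquad u=([\Psi,\xi_i])_{i\le d}.
\]
These are variations of the solution by gauge transformations which preserve $A_y=0$. So they satisfy \eqref{lin}. They vanish to infinite order at $y=0$, since $[F,\xi_i]$ is the exterior covariant derivative of $D\xi_i$. Moreover $\pa_t$ acts on them as a constant matrix. At any fixed time, \eqref{lin} therefore becomes
\[
|(V\pa_y^2+\lap)u|\les|u|+|\pa_yu|+|\nabb u|+|W|,\qquad |\pa_yW|\les|u|+|\nabb u|.
\]

Extend $u$ and $W$ by zero to $y<0$, and fix $0<y_1<y_+$. The operator on the left is elliptic on $[0,y_1]\times S^2$ and has a real scalar principal symbol. Let $\phi=e^{-ky}$ with $k$ large. The classical Carleman estimate \cite[Chapter 28]{Ho} states that for $\tilde u$ supported in this set and for large $K$,
\[
K\|e^{K\phi}(|\tilde u|+|\pa_y\tilde u|+|\nabb\tilde u|)\|^2\les\|e^{K\phi}(V\pa_y^2+\lap)\tilde u\|^2.
\]
Integration by parts gives $K\|e^{K\phi}\widetilde W\|\les\|e^{K\phi}\pa_y\widetilde W\|$ for $\widetilde W$ with the same support. Cut off near $y_1$, where the weight is smallest, and let $K\to\infty$ as in the previous proof. This gives $w=0$ for $0\le y<y_+$.
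\end{proof}

\subsection{The proof of Theorem \ref{thm:rigid}}
By Propositions \ref{prop:half} and \ref{prop:glue}, $i_TF=D\Phi_-$ on all of $\R\times\Sigma$. Put
\[
q=\frac{\xi}{y_+-y_-},\qquad \Theta=\Phi_--(y-y_-)q.
\]
Then $Dq=0$, $D_t\Theta=0$, $D_y\Theta=\rho-q$, and $\Theta$ vanishes on both horizons. We have $2T=(1-b)L+(1+b)\Lb$, so $2\D\Theta=(1-b)\alpha+(1+b)\ab$. The equations for $\rho$ in \eqref{null} give
\[
\dv\D\Theta=bD_t\rho-VD_y\rho=b[\rho,\Theta]-VD_y^2\Theta.
\]
Pair this with $\Theta$. The bracket drops out, and for $y_-<y<y_+$ we find
\[
\frac12\pa_y^2\int_{S^2}|\Theta|^2=\int_{S^2}\big(|D_y\Theta|^2+V^{-1}|\D\Theta|^2\big)\ge0.
\]
A nonnegative convex function which vanishes at both ends of an interval is zero. Hence $\Theta=0$, so $\rho=q$ and $i_TF=q\,dy$. This is \eqref{CS}. \qed

\section{Proof for Theorem \ref{thm:final}}\label{sec:final}

Let $t_n\to\infty$. In the proof of Theorem \ref{thm:bound} we obtained uniform $C^k$ bounds for the connection forms and transition functions, on a cover which is periodic in time. By the Arzel\`a-Ascoli theorem, those of the translates $A(t_n+\cdot\,)$ converge in $C^\infty_{\rm loc}$ along a subsequence. By the usual patching of gauges \cite{Uh}, the translates converge after gauge transformations to a smooth solution $A_\infty$ on $\R\times\Sigma$. All covariant derivatives of its curvature are bounded.

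By \eqref{flux} and $\cE\ge0$,
\[
\int_0^\infty\big(\E_+(t,y_+)+\E_-(t,y_-)\big)\,dt\le\tfrac14\cE(0).
\]
So the flux of the translates over any bounded time interval tends to zero, and $A_\infty$ has $\Psi_\pm=0$ on $\cH_\pm$. By Theorem \ref{thm:rigid} it is Coulomb-static. This proves (1).

The quantities in (2) are gauge invariant and vanish for Coulomb-static solutions. If one of them stayed away from zero along a sequence of times, we would contradict (1).

For (3), consider the Hausdorff space of gauge classes of smooth pairs $(A|_{\Sigma_t},i_TF|_{\Sigma_t})$, with the $C^\infty$ topology. A Coulomb-static solution is determined by this pair. By (1) the orbit of the solution is precompact in this space. The set of limits is the intersection over $t_1$ of the closures of the arcs $t\ge t_1$. As a nested intersection of compact connected sets, it is compact and connected. By \eqref{flux} and the smooth convergence, each limit has energy $\lim_{t\to\infty}\cE(t)$, which is $\cE(0)$ minus the total flux. This completes the proof of Theorem \ref{thm:final}.

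The first claim of Corollary \ref{cor} holds because a connected set with an isolated point is a single point. The second follows from (2), since a periodic function which tends to zero vanishes identically. \qed

\end{document}
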